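\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Euler hydrodynamics with bounded artificial viscosity]{Euler hydrodynamics beyond shocks for lattice gases with bounded artificial viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
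A lattice gas with finitely many states per site, a conserved charge, and arbitrary finite-range rates is coupled to a local heat bath, which acts as an artificial viscosity. The compensated compactness approach to such systems requires the intensity of the viscosity to diverge with the scaling parameter $N$. We prove that any fixed intensity above a threshold is enough. In one dimension, the density converges for all times and for all initial profiles to the entropy solution of a scalar conservation law, and the height function is within $N^{-1/4+\eps}$ of the corresponding viscosity solution. No information on the invariant measures or on the shape of the flux is used. If product measures are invariant, we obtain the hydrodynamic limit in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Driven lattice gases are standard models for the transport of a conserved quantity far from equilibrium \cite{KLS84,Spo91,KL99}. When space and time are rescaled by the same large factor $N$, their density is expected to solve a conservation law
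\begin{equation}\label{eq:CL}
\partial_t\rho+\operatorname{div}J(\rho)=0\quad\mbox{in }\R^d,\ t>0,\qquad \rho(0)=\rho^0 .
\end{equation}
Solutions to \eqref{eq:CL} develop shocks, after which weak solutions are no longer unique. Deriving the entropy solution from a general microscopic dynamics is a long-standing problem. A well-established way to approach it is to add a symmetric conservative noise, called artificial viscosity, whose intensity is sent to infinity with $N$. In this work, we show that for one conservation law the intensity can be kept fixed, so that the microscopic dynamics does not depend on $N$ at all.

We consider the following class of models. Let $E$ be a finite set of states and let $n:E\to\{0,\dots,K\}$, $K\geq1$, be a surjective function, the charge. Let $\Lambda=\{0,\dots,R\}^d$ with $R\geq1$, and write $n(a)=\sum_{y\in\Lambda}n(a(y))$ for $a\in E^\Lambda$. A lattice gas is given by rates $c(a,b)\geq0$, $a,b\in E^\Lambda$, subject to the single condition that $c(a,b)=0$ if $n(a)\neq n(b)$. We set $\|c\|=\max_a\sum_bc(a,b)$. To define the viscosity, we fix a strictly positive probability $w$ on $E$ such that $p_i=w(n=i)$ satisfies
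\begin{equation}\label{eq:logconcave}
p_i^2>p_{i-1}\,p_{i+1}\qquad\mbox{for }0<i<K.
\end{equation}
Such a $w$ always exists (take $p$ binomial), and \eqref{eq:logconcave} is void if $K=1$. Let $U_s$ be the measure $w^{\otimes\Lambda}$ conditioned on total charge $s$. We study the Markov process $(\eta_t)$ on $E^{\Z^d}$ with generator
\begin{equation}\label{eq:generator}
L=\sum_{x\in\Z^d}G_x,\qquad Gf(a)=\sum_{b\in E^\Lambda}\big(c(a,b)+\sigma\,U_{n(a)}(b)\big)\big(f(b)-f(a)\big),
\end{equation}
where $G_x$ is $G$ acting on the box $x+\Lambda$. In words, besides following the rates $c$, each box is resampled at rate $\sigma$, conditionally on its charge. For $E=\{0,1\}$, this is a uniform shuffle of the box. The class contains exclusion processes with arbitrary speed change, moves of several particles at once, multi-lane models, and particles with internal states.

As long as the solution to \eqref{eq:CL} is smooth and the invariant measures are known, the relative entropy method \cite{Yau91} applies. Beyond shocks, there are two general approaches. The first one concerns attractive systems and goes back to \cite{Ros81}. Attractive processes with product invariant measures were treated in every dimension in \cite{Rez91}. In one dimension, explicit invariant measures were dispensed with in \cite{Sep99,Rez01,BGRS06}; see the survey \cite{BGRS19} and the recent work \cite{SSS26}. Criteria for attractiveness that go beyond the basic coupling were found in \cite{GS10,GS23}. In these works, the state of a site is an occupation number or a height, and the rates obey monotonicity conditions.

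The second approach, due to Fritz, is a stochastic version of compensated compactness \cite{Fri04,FT04,FN06}. It needs no monotonicity and also applies to certain systems of two conservation laws. However, it is one-dimensional, it uses explicit invariant measures, and the intensity of the (nearest-neighbour) viscosity has to satisfy $\sqrt N\ll\sigma\ll N$. The original dynamics then accounts for a vanishing fraction of all transitions. Our results remove these three restrictions in the scalar case, for a viscosity with the same range as the interaction: $\sigma$ is fixed, and either the invariant measures or the dimension can be arbitrary.

We use the following notions.

\begin{Def}\label{def:entropy}
A function $\rho\in C([0,\infty);L^1_{\rm loc}(\R^d))$ with values in $[0,K]$ is the {\em entropy solution} to \eqref{eq:CL} (see \cite{Kru70}) if, for all $k\in[0,K]$ and $0\leq\varphi\in C_c^\infty([0,\infty)\times\R^d)$,
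\begin{equation}\label{eq:kruzkov}
\int_0^\infty\!\!\int_{\R^d}\mathcal K_{k,\varphi}(t,x,\rho(t,x))\diff x\diff t+\int_{\R^d}|\rho^0-k|\,\varphi(0,x)\diff x\geq0,
\end{equation}
where $\mathcal K_{k,\varphi}(t,x,r)=|r-k|\,\partial_t\varphi+\sgn(r-k)(J(r)-J(k))\cdot\nabla\varphi$. A sequence of random configurations $\eta^N$ has {\em profile} $\rho^0$ if, for all $\psi\in C_c^\infty(\R^d)$,
$$
N^{-d}\sum_{x\in\Z^d}\psi(x/N)\,n(\eta^N(x))\to\int_{\R^d}\psi\rho^0\diff x\quad\mbox{in probability}.
$$
\end{Def}

\begin{Def}\label{def:height}
Let $d=1$. A {\em state} is a pair $\omega=(\eta,h)$, where the {\em height function} $h:\Z\to\Z$ satisfies $h(x)-h(x-1)=n(\eta(x))$. The process $\omega_t=(\eta_t,h_t)$ is defined by the rule that an update of the box $x+\Lambda$ does not change $h$ outside $\{x,\dots,x+R-1\}$.
\end{Def}

Thus, $h_0(x)-h_t(x)$ is the net charge that has crossed the bond $(x,x+1)$. The microscopic current is $j=GX$, where $X(a)=\sum_{y\in\Lambda}y\,n(a(y))$. If $d=1$ and the process is stationary and translation invariant, then $\EE[h_0(0)-h_t(0)]=t\,\EE j$.

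The macroscopic height solves $\partial_tH+J(\partial_xH)=0$. We recall the facts on this equation that we need; see \cite{CL83} for (a), \cite{BE84} for (b), and \cite{KR02} for (c), where general data follow by approximation.

\begin{lem}\label{lem:HJ}
Let $J:\R\to\R$ be Lipschitz with constant $v$. For a Lipschitz function $f$, let $S_tf$ be the viscosity solution to $\partial_tH+J(\partial_xH)=0$ with $H(0)=f$.
\begin{itemize}
\item[(a)] The semigroup $S_t$ commutes with translations and with the addition of constants, it is invariant under the scaling $H\mapsto N^{-1}H(Nt,Nx)$, and
$$
S_tf(x)-S_tg(x)\leq\max_{|y|\leq vt}(f-g)(x+y).
$$
\item[(b)] If $f$ is concave, then $S_tf(0)=\inf_{\rho\in\R}\big\{\sup_{y\in\R}(f(y)-\rho y)-tJ(\rho)\big\}$. If $f$ is convex, the same holds with $\inf$ and $\sup$ exchanged.
\item[(c)] If $0\leq f'\leq K$, then $\partial_xS_tf$ is the entropy solution with datum $f'$. In particular, it takes values in $[0,K]$.
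\end{itemize}
\end{lem}

A flux given on $[0,K]$ is extended to $\R$ by constants. Below, $\gamma>0$ is the constant from Proposition~\ref{prop:levels}. It depends only on $E$, $n$, $w$, and $\Lambda$. We can now state the main theorem.

\begin{thm}\label{thm:main}
Let $d=1$, let the rates $c$ be arbitrary, and let $\sigma>\|c\|/\gamma$. There exists a Lipschitz function $J:[0,K]\to\R$ with the following property. For all $\eps,M>0$, there is a constant $C$ such that, for every initial state and every $N\geq1$,
\begin{equation}\label{eq:main}
\PP\Big(\sup_{0\leq t\leq N}\ \max_{x\in\Z,\,|x|\leq N}|h_t(x)-S_th_0(x)|>N^{3/4+\eps}\Big)\leq CN^{-M},
\end{equation}
where $h_0$ is interpolated linearly.
\end{thm}

The hydrodynamic limit follows, and the flux can be identified with the stationary current on a large ring.

\begin{cor}\label{cor:hydro}
In the setting of Theorem~\ref{thm:main}, the following holds.
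\begin{itemize}
\item[(a)] If $\eta_0^N$ has a measurable profile $\rho^0$, then $\eta^N_{Nt}$ has profile $\rho(t)$ for every $t\geq0$, where $\rho$ is the entropy solution to \eqref{eq:CL}.
\item[(b)] The stationary expectation $j_{\ell,m}$ of $j$ for the process on $\Z/\ell\Z$ with total charge $m$ satisfies $|j_{\ell,m}-J(m/\ell)|\leq C_\eps\,\ell^{-1/2+\eps}$ for $\ell>R$.
\end{itemize}
\end{cor}

For $\rho\in(0,K)$, let $\nu_\rho$ be the product measure whose marginal is proportional to $w(e)z^{n(e)}$, with $z$ chosen so that the mean charge is $\rho$. We define $\nu_0$ and $\nu_K$ by continuity. These measures are reversible for the heat bath. When they are also invariant for the rates $c$, any dimension is allowed.

\begin{thm}\label{thm:multi}
Let $d\geq1$ and $\sigma>\|c\|/\gamma$, and assume that all $\nu_\rho$ are invariant for \eqref{eq:generator}. Let $\rho^0:\R^d\to[0,K]$ be continuous and let the variables $\eta_0^N(x)$ be independent, with the one-site law of $\nu_{\rho^0(x/N)}$. Then $\eta^N_{Nt}$ has profile $\rho(t)$ for every $t\geq0$, where $\rho$ is the entropy solution to \eqref{eq:CL} with $J(\rho)=\nu_\rho(j)$. This flux does not depend on $\sigma$.
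\end{thm}

\begin{rem}\label{rem:scope}
We comment on the hypotheses.
\begin{itemize}
\item[i)] In Theorem~\ref{thm:main}, the flux may depend on $\sigma$ and may have many inflection points. The total rates $c+\sigma U$ covered by the theorem contain an open subset of the space of all conservative rates on $\Lambda$. Hence, the validity of the Euler limit is stable under arbitrary small conservative perturbations of the same range.
\item[ii)] Suppose that $E=\{0,1\}$ and that $c$ moves one particle at a time. Then the heat bath can be replaced by ordinary stirring, in which every pair of sites of every box is exchanged at rate $\sigma$. All three results then hold for $\sigma>\|c\|$; see Appendix~\ref{app:stirring}.
\item[iii)] Some lower bound on $\sigma$ is necessary, even if the $\nu_\rho$ are invariant; see Remark~\ref{rem:small}.
\end{itemize}
\end{rem}

For Theorem~\ref{thm:multi}, we rely on the uniqueness of measure-valued solutions, due to DiPerna \cite{DiP85}. The version with the initial datum included in the inequalities can be found in \cite{Cha99}.

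\begin{thm}\label{thm:diperna}
Let $J$ be smooth, let $\rho^0:\R^d\to[0,K]$ be measurable, and let $(Y_{t,x})$ be a measurable family of probability measures on $[0,K]$. Suppose that \eqref{eq:kruzkov} holds for all $k$ and $\varphi$ when $\mathcal K_{k,\varphi}(t,x,\rho(t,x))$ is replaced by $\int\mathcal K_{k,\varphi}(t,x,r)\,Y_{t,x}(\diff r)$. Then, for a.e.\ $(t,x)$, $Y_{t,x}$ is the Dirac mass at the value of the entropy solution.
\end{thm}

The strategy is modelled on numerical analysis, where a bounded amount of viscosity makes the Lax--Friedrichs scheme monotone \cite{CM80}. For particles, the basic coupling does not detect such an effect. However large $\sigma$ is, one extra particle changes the rates of its neighbours and so creates new discrepancies. We use instead the partial order on $E$ in which distinct states are comparable exactly when their charges differ. For this order, the heat bath is monotone with a margin, by a strict form of a theorem of Efron \cite{Efr65} (see also \cite{Har74}). The margin absorbs any small conservative perturbation. Strassen's theorem then gives a coupling in which discrepancies are never created.

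This coupling is not explicit, and it does not preserve the order of height functions. In Proposition~\ref{prop:comparison}, we show that a weighted total variation of the height difference is a supermartingale. Hence, heights stay ordered up to a logarithmic error. This is a quantitative form of the macroscopic stability of Bramson and Mountford \cite{BM02}; an estimate in the same spirit for the stochastic six-vertex model appears in \cite{ACH24}. Martingale concentration, used as in first-passage percolation \cite{Kes93}, shows that flat heights remain almost flat. This defines $J$ without any reference to invariant measures. We conclude as in the error analysis of monotone schemes \cite{CL84}. Given the coupling, the proof of Theorem~\ref{thm:multi} follows the scheme of Rezakhanlou \cite{Rez91}.

Three questions are not answered here. We do not know whether nearest-neighbour stirring of fixed intensity suffices when the interaction has longer range. We cannot treat $d\geq2$ without known invariant measures. Finally, the heat bath destroys all conserved quantities other than the charge, so the method says nothing about systems of conservation laws.

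\section{Proofs of Theorem \ref{thm:main}, Corollary \ref{cor:hydro}, and Theorem \ref{thm:multi}}

For $e,e'\in E$, we write $e\preceq e'$ if $e=e'$ or $n(e)<n(e')$. We also set
$$
\delta(e,e')=\begin{cases}2&\mbox{if }e\neq e'\mbox{ and }n(e)=n(e'),\\ |n(e)-n(e')|&\mbox{otherwise}.\end{cases}
$$
This is the distance in the graph that joins any two states whose charges differ by one. On $E^\Lambda$, we use the product order and the distance $\delta(a,a')=\sum_y\delta(a(y),a'(y))$. Then
\begin{equation}\label{eq:comparable}
\delta(a,a')\geq|n(a)-n(a')|,\quad\mbox{with equality iff $a$ and $a'$ are comparable}.
\end{equation}
Let $\Omega_s=\{a\in E^\Lambda:n(a)=s\}$. A {\em link} is a pair $(a,a')\in\Omega_s\times\Omega_{s+1}$ with $a\preceq a'$. The two configurations of a link differ at exactly one site. We write $\osc_sf$ for the oscillation of $f$ on $\Omega_s\cup\Omega_{s+1}$. We begin with the strict monotonicity of the heat bath.

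\begin{proposition}\label{prop:levels}
For $0\leq s<K|\Lambda|$, there is a coupling of $U_s$ and $U_{s+1}$ whose support is the set of all links in $\Omega_s\times\Omega_{s+1}$. If $\gamma>0$ is the smallest mass given to a link by these couplings, then every nondecreasing $f:E^\Lambda\to\R$ satisfies
\begin{equation}\label{eq:margin}
U_{s+1}(f)-U_s(f)\geq\gamma\,\osc_sf .
\end{equation}
\end{proposition}

\begin{proof}
\underline{Step 1: Two integer variables.} Let $X_1$, $X_2$ be independent, with laws $p$, $q$ that are positive and strictly log-concave on intervals of integers and vanish elsewhere. For $k<l$, log-concavity gives
$$
\Delta_{kl}:=q_{s-k}\,q_{s+1-l}-q_{s+1-k}\,q_{s-l}\geq0,
$$
and $\Delta_{k,k+1}>0$ whenever $q_{s-k}>0$. The law $r$ of $X_1+X_2$ is again strictly log-concave, since the Cauchy--Binet formula yields
$$
r_s^2-r_{s-1}r_{s+1}=\sum_{k<l}(p_kp_{l-1}-p_{k-1}p_l)\,\Delta_{kl},
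$$
where all terms are nonnegative and the term $l=k+1$ is positive if $p_kq_{s-k}>0$.

Suppose that $r_sr_{s+1}>0$. Let $F$ and $F'$ be the distribution functions of $X_1$ given $X_1+X_2=s$ and given $X_1+X_2=s+1$. We assign the mass $F(i)-F'(i)$ to the transition $(i,s-i)\to(i+1,s-i)$ and the mass $F'(i)-F(i-1)$ to the transition $(i,s-i)\to(i,s+1-i)$. These masses have the two conditional laws as marginals. Moreover,
$$
r_sr_{s+1}\big(F(i)-F'(i)\big)=\sum_{k\leq i<l}p_kp_l\,\Delta_{kl}\geq p_ip_{i+1}\Delta_{i,i+1}.
$$
So the first mass is nonnegative, and it is positive if $p_ip_{i+1}q_{s-i}>0$. The second mass is the first one with the roles of $X_1$ and $X_2$ exchanged. We have thus found a coupling that raises one variable by one and charges every possible transition of this kind.

\underline{Step 2: Induction on the number of sites.} For one site, we couple $w(\cdot\mid n=s)$ and $w(\cdot\mid n=s+1)$ independently. For a larger set, we split it into two nonempty parts. By \eqref{eq:logconcave} and Step~1, their charges have strictly log-concave laws, and we couple these charges as in Step~1. In the part whose charge is raised, we use the induction hypothesis. In the other part, we draw one configuration for both copies. The support of the resulting coupling is the set of all links.

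\underline{Step 3: Proof of \eqref{eq:margin}.} We check that the links connect $\Omega_s\cup\Omega_{s+1}$. Each element of $\Omega_{s+1}$ is linked to one of $\Omega_s$. Following two links, we can transfer a unit of charge from any site of positive charge to any other site of charge less than $K$, and choose freely the new states at both sites among those of the right charge. Hence, we can reach any distribution of the charge. The state at a single site $y$ can also be replaced by any other of the same charge. Indeed, if this charge is less than $K$, we raise it and lower it again. If it equals $K$, we transfer a unit to a site that is not full, which exists as $s<K|\Lambda|$, and bring it back.

The left-hand side of \eqref{eq:margin} is at least $\gamma$ times the sum of the nonnegative increments $f(a')-f(a)$ over all links. This sum is at least $\osc_sf$, because a minimizer and a maximizer are joined by a path that uses no link twice.
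\end{proof}

The next proposition contains all that the rest of the proof needs to know about the viscosity.

\begin{proposition}\label{prop:coupling}
Let $\sigma>\|c\|/\gamma$. Then $G=\lambda(P-I)$ for some $\lambda>0$ and a Markov kernel $P$, and for all $a,a'\in E^\Lambda$ there is a coupling $(b,b')$ of $P(a,\cdot)$ and $P(a',\cdot)$ such that:
\begin{itemize}
\item[(C1)] $\delta(b,b')\leq\delta(a,a')$ almost surely;
\item[(C2)] if $a$, $a'$ are not comparable, then $\delta(b,b')<\delta(a,a')$ with positive probability;
\item[(C3)] if $a$, $a'$ are comparable and distinct, then for each $y\in\Lambda$, $b(y)\neq b'(y)$ with positive probability.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $\sigma_0\in(\|c\|/\gamma,\sigma)$. The part of $G$ given by $c$ can be written as $\|c\|(Q-I)$ with a Markov kernel $Q$ that conserves the charge. Let $U(a,\cdot)=U_{n(a)}$ and
$$
P_0=\frac{\|c\|Q+\sigma_0U}{\|c\|+\sigma_0},\qquad\lambda=\|c\|+\sigma,\qquad\kappa=\frac{\sigma-\sigma_0}{\lambda},\qquad P=(1-\kappa)P_0+\kappa U .
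$$
Then $G=\lambda(P-I)$. For any $a\in\Omega_s$, $a'\in\Omega_{s+1}$, and any nondecreasing $f$, \eqref{eq:margin} gives
$$
(\|c\|+\sigma_0)\big(P_0f(a')-P_0f(a)\big)\geq(\sigma_0\gamma-\|c\|)\osc_sf\geq0 .
$$
Strassen's theorem \cite{Str65} states that two probability measures on a finite partially ordered set, which are ordered when tested against nondecreasing functions, have an ordered coupling. Therefore, $P_0(a,\cdot)$ and $P_0(a',\cdot)$ have a coupling supported on links.

Now let $a$, $a'$ be arbitrary. If $n(a)\neq n(a')$, we pick one configuration of each intermediate charge and glue the successive couplings. The outputs are comparable, and (C1) follows from \eqref{eq:comparable}. If $n(a)=n(a')$ and $a\neq a'$, we glue two couplings through a configuration of adjacent charge, so that $\delta(b,b')\leq2\leq\delta(a,a')$. If $a=a'$, we take $b=b'$. This defines the coupling for $P_0$.

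For $U$, we glue the couplings of Proposition~\ref{prop:levels} if $n(a)\neq n(a')$, and we take $b=b'$ otherwise. The outputs are always comparable, so (C1) and (C2) follow from \eqref{eq:comparable}. If $n(a)\neq n(a')$, the first link raises the charge at any given site with positive probability, which gives (C3). It remains to mix the two couplings with the weights $1-\kappa$ and $\kappa$.
\end{proof}

We construct the process by attaching to the boxes independent Poisson clocks of rate $\lambda$ and applying $P$ when a clock rings. Applying the coupling of Proposition~\ref{prop:coupling} instead, we obtain the {\em coupled process}, with generator $\bar L$. By (C1), \eqref{eq:comparable}, and the conservation of charge, $a\preceq a'$ implies $b\preceq b'$.

Until the proof of Theorem~\ref{thm:multi}, we assume that $d=1$. The letter $T$ denotes an integer with $T\geq2$, $\|\cdot\|_p$ is the $L^p(\PP)$ norm with $p\geq2$, and constants never depend on the initial state. We need two elementary estimates, which are proved in Appendix~\ref{app:estimates}. They hold with a suitable integer $v\geq R$. First, $\EE|h_t(x)-h_0(x)|\leq Ct$ and
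\begin{equation}\label{eq:poisson}
\begin{split}
\Big\|\sup_{s\leq t}|h_s(x)-h_0(x)|\Big\|_p&\leq C_p(1+t),\\
\Big\|\max_{|x|\leq vT}\sup_{s\leq1}|h_s(x)-h_0(x)|\Big\|_p&\leq C_p\log T .
\end{split}
\end{equation}
Second, if two initial states have the same configuration on $(-vT,vT]$ and the same height at $0$, then the processes can be coupled so that
\begin{equation}\label{eq:speed}
\PP\big(h_t(0)\neq h'_t(0)\mbox{ for some }t\leq T\big)\leq2e^{-T}.
\end{equation}
This remains true if one of the processes lives on a ring of length at least $4vT$.

Let $u_t(\omega)=\EE_\omega h_t(0)$. We now prove the approximate comparison principle for heights.

\begin{proposition}\label{prop:comparison}
For all states $\omega=(\eta,h)$, $\omega'=(\eta',h')$ and all $t\leq T$,
$$
u_t(\omega)-u_t(\omega')\leq\max_{|x|\leq vT}\big(h(x)-h'(x)\big)+C\log T .
$$
\end{proposition}

\begin{proof}
Adding an integer to $h$, we may assume that the maximum is zero. Outside $(-vT,vT]$, we replace both configurations by one fixed element of $E$. By \eqref{eq:poisson}, \eqref{eq:speed}, and the Cauchy--Schwarz inequality, this changes $u_t(\omega)$ and $u_t(\omega')$ by at most a constant. We run the coupled process and set $g_t=h_t-h_t'$. Then $g_0\leq0$ on $\Z$. By (C1), the sum of the numbers $\delta_t(y):=\delta(\eta_t(y),\eta'_t(y))$ never exceeds $4KvT$. For $\theta>0$, we define
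$$
V_t=\sum_{y\in\Z}\delta_t(y)\int_0^1\exp\big(\theta r\,g_t(y)+\theta(1-r)\,g_t(y-1)\big)\diff r .
$$
If $g_t(y)\neq g_t(y-1)$, the term with index $y$ equals $\theta^{-1}|e^{\theta g_t(y)}-e^{\theta g_t(y-1)}|$.

We claim that $V_t$ is a supermartingale for small $\theta$. Consider an update of the box $x+\Lambda$, with inputs $a,a'$ and outputs $b,b'$. It can only affect the terms with $y\in x+\Lambda$, and it does not change $g(x-1)$ and $g(x+R)$. If $a$ and $a'$ are comparable, so are $b$ and $b'$. In this case, both before and after the update, $g$ is monotone on $[x-1,x+R]$ and the terms in question add up to $\theta^{-1}|e^{\theta g(x+R)}-e^{\theta g(x-1)}|$. So $V$ does not change.

If $a$ and $a'$ are not comparable, (C1) and (C2) give $\EE\,\delta(b,b')\leq(1-\kappa')\,\delta(a,a')$. Here, $\kappa'\in(0,1)$ is uniform because there are finitely many inputs. On the box, $g$ differs from $g(x-1)$ by at most $B=K(R+1)$, before and after the update. The expected change of $V$ is therefore at most
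$$
e^{\theta g(x-1)}\,\delta(a,a')\,\big((1-\kappa')e^{\theta B}-e^{-\theta B}\big),
$$
which vanishes if we define $\theta$ by $e^{-2\theta B}=1-\kappa'$. Since $V$ is nonnegative and jumps at a bounded rate, the claim follows.

Far to the left, $g_t$ equals $g_0(-vT)\leq0$. Summing the increments of $e^{\theta g_t}$, we find that $e^{\theta g_t(0)}\leq1+\theta V_t$. As $\EE V_t\leq V_0\leq4KvT$, Jensen's inequality yields $\EE g_t(0)\leq\theta^{-1}\log(1+4\theta KvT)$.
\end{proof}

\begin{proposition}\label{prop:planes}
There is a function $J:[0,K]\to\R$ with Lipschitz constant at most $v$ such that the following holds for every initial state, $x\in\Z$, $\rho\in[0,K]$, and $\eps\in(0,1/2)$:
\begin{align}
\|h_t(x)-\EE h_t(x)\|_p&\leq C_p\sqrt T\log T\qquad\mbox{for }t\leq T,\label{eq:concentration}\\
\EE h_T(x)+TJ(\rho)&\leq\max_{|y|\leq vT}\big(h_0(x+y)-\rho y\big)+C_\eps T^{1/2+\eps},\label{eq:upper}\\
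\EE h_T(x)+TJ(\rho)&\geq\min_{|y|\leq vT}\big(h_0(x+y)-\rho y\big)-C_\eps T^{1/2+\eps}.\label{eq:lower}
\end{align}
\end{proposition}

\begin{proof}
\underline{Step 1: Concentration.} By translation invariance, we take $x=0$. Let $t_i=it/T$ and let $(\mathcal F_s)$ be the natural filtration. The martingale $M_i=u_{t-t_i}(\omega_{t_i})$, $0\leq i\leq T$, starts at $\EE h_t(0)$ and ends at $h_t(0)$. Its increments are
$$
M_i-M_{i-1}=Z_i-\EE[Z_i\mid\mathcal F_{t_{i-1}}],\qquad Z_i=u_{t-t_i}(\omega_{t_i})-u_{t-t_i}(\omega_{t_{i-1}}).
$$
Proposition~\ref{prop:comparison} and \eqref{eq:poisson} give $\|Z_i\|_p\leq C_p\log T$. Now \eqref{eq:concentration} follows from the inequalities of Burkholder and Minkowski. Choosing $p$ large, we also obtain
\begin{equation}\label{eq:maxconcentration}
\EE\max_{|x|\leq4vT}|h_t(x)-\EE h_t(x)|\leq C_\eps T^{1/2+\eps}\qquad\mbox{for }t\leq T.
\end{equation}

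\underline{Step 2: Flat heights.} Fix a state $\omega^\rho$ with height $x\mapsto\lfloor\rho x\rfloor$ and let $\alpha_\rho(t)=u_t(\omega^\rho)$. We compare $\omega^\rho$ with a translate of an arbitrary initial state. By Proposition~\ref{prop:comparison}, for $t\leq T$,
\begin{equation}\label{eq:sandwich}
\begin{split}
\min_{|y|\leq vT}\big(h_0(x+y)-\rho y\big)-C\log T&\leq\EE h_t(x)-\alpha_\rho(t)\\
&\leq\max_{|y|\leq vT}\big(h_0(x+y)-\rho y\big)+C\log T .
\end{split}
\end{equation}
Start the process from $\omega^\rho$ and let $s,t\leq T$. Then \eqref{eq:sandwich} shows that $|\EE h_s(y)-\rho y-\alpha_\rho(s)|\leq C\log T$ for all $y$. Next, $\alpha_\rho(s+t)=\EE u_t(\omega_s)$. We apply \eqref{eq:sandwich} with the initial state $\omega_s$ and use \eqref{eq:maxconcentration}:
\begin{equation}\label{eq:additive}
\begin{split}
|\alpha_\rho(s+t)-\alpha_\rho(s)-\alpha_\rho(t)|&\leq\EE\max_{|y|\leq vT}|h_s(y)-\rho y-\alpha_\rho(s)|+C\log T\\
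&\leq C_\eps T^{1/2+\eps}.
\end{split}
\end{equation}

\underline{Step 3: The flux.} By \eqref{eq:additive}, $2^{-i}\alpha_\rho(2^it)$ is a Cauchy sequence for each $t\geq0$, and its limit is an additive function of $t$. The limit is bounded in absolute value by $Ct$, so it is linear. We call it $-tJ(\rho)$. Summing \eqref{eq:additive} over dyadic scales gives
$$
|\alpha_\rho(T)+TJ(\rho)|\leq C_\eps\sum_{i\geq0}2^{-i}(2^iT)^{1/2+\eps}\leq C_\eps' T^{1/2+\eps}.
$$
Together with \eqref{eq:sandwich}, this proves \eqref{eq:upper}--\eqref{eq:lower}. Finally, Proposition~\ref{prop:comparison} gives $|\alpha_\rho(T)-\alpha_{\rho'}(T)|\leq vT|\rho-\rho'|+C\log T$. We divide by $T$ and let $T\to\infty$ to get the Lipschitz bound.
\end{proof}

With these propositions at hand, we turn to the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $N$ is large and $\eps<1/2$. Let $H(t)=S_th_0$, $T=\lceil\sqrt N\rceil$, and $D=T^{3/2}$.

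\underline{Step 1: Regularization of $H$.} We set
$$
F(t,x)=\min_{z\in\R}\Big\{H(t,x-z)+\frac{z^2}{2D}\Big\}.
$$
Since $0\leq\partial_xH\leq K$, we have $H-K^2D/2\leq F\leq H$, and every minimizer $z$ lies in $[0,KD]$. Using $z+y$ as a competitor at the point $x+y$, we see that, with $\rho=z/D\in[0,K]$,
\begin{equation}\label{eq:semiconcave}
F(t,x+y)\leq F(t,x)+\rho y+\frac{y^2}{2D}\qquad\mbox{for all }y\in\R.
\end{equation}
Moreover, $F(t)\leq H(t,\cdot-z)+z^2/(2D)$ for each $z$, so Lemma~\ref{lem:HJ}(a) implies that $S_TF(t)\leq F(t+T)$.

We claim that for every $(t,x)$ there is $\rho\in[0,K]$ such that
\begin{equation}\label{eq:consistency}
\beta(\rho):=\max_{|y|\leq vT}\big(F(t,x+y)-\rho y\big)\leq F(t+T,x)+TJ(\rho)+2v^2\sqrt T .
\end{equation}
Consider the concave function $\Phi(y)=\min_{\rho\in[0,K]}(\beta(\rho)+\rho y)$. For $|y|\leq vT$,
$$
F(t,x+y)\leq\Phi(y)\leq F(t,x+y)+\frac{(2vT)^2}{2D},
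$$
where the upper bound comes from \eqref{eq:semiconcave} at the point $x+y$. By the lower bound, $\sup_y(\Phi(y)-\rho y)\geq\beta(\rho)$ for $\rho\in[0,K]$. For other $\rho$, this supremum is infinite. Hence, Lemma~\ref{lem:HJ}(b) and (a) give
$$
\min_{\rho\in[0,K]}\big(\beta(\rho)-TJ(\rho)\big)\leq S_T\Phi(0)\leq(S_TF(t))(x)+2v^2\sqrt T,
$$
and \eqref{eq:consistency} follows.

\underline{Step 2: Iteration.} For $0\leq i\leq T$, let $W_i=\{x\in\Z:|x|\leq N+vT(T-i)\}$. Let $\mathcal G$ be the event that, for all $i<T$ and $x\in W_0$,
$$
\big|h_{(i+1)T}(x)-\EE[h_{(i+1)T}(x)\mid\mathcal F_{iT}]\big|\leq T^{1/2+\eps},\qquad\sup_{s\leq T}|h_{iT+s}(x)-h_{iT}(x)|\leq T^{3/2}.
$$
There are $O(T^3)$ conditions. By \eqref{eq:concentration} and \eqref{eq:poisson} with large $p$, $\PP(\mathcal G^c)\leq CN^{-M}$.

Let $e_i=\max_{W_i}(h_{iT}-F(iT))$, so that $e_0\leq K^2D/2$. Take $x\in W_{i+1}$ and choose $\rho$ as in \eqref{eq:consistency} with $t=iT$. On $\mathcal G$, the Markov property and \eqref{eq:upper} yield
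$$
h_{(i+1)T}(x)\leq e_i+\beta(\rho)-TJ(\rho)+CT^{1/2+\eps}\leq e_i+F((i+1)T,x)+C'T^{1/2+\eps}.
$$
Thus $e_i\leq CT^{3/2+\eps}$, and so $h_{iT}\leq H(iT)+CT^{3/2+\eps}$ on $W_T$, for all $i\leq T$. The lower bound is obtained in the same way from the function $\max_z\{H(t,x+z)-z^2/(2D)\}$, the convex case of Lemma~\ref{lem:HJ}(b), and \eqref{eq:lower}. Between the times $iT$, the height changes by at most $T^{3/2}$ on $\mathcal G$, and $H$ changes by at most $T\max|J|$. Since $T^2\geq N$ and $CT^{3/2+\eps}\leq N^{3/4+\eps}$ for large $N$, we obtain \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hydro}]
For (a), we normalize $h_0^N(0)=0$. The functions $N^{-1}h_0^N(N\cdot)$ are uniformly Lipschitz, and they converge locally uniformly, in probability, to $f(x)=\int_0^x\rho^0$. We apply Theorem~\ref{thm:main} conditionally on the initial state, with a large multiple of $N$ in place of $N$. By Lemma~\ref{lem:HJ}(a), $N^{-1}h^N_{Nt}(N\cdot)\to S_tf$ locally uniformly in probability. A summation by parts and Lemma~\ref{lem:HJ}(c) finish the proof of (a).

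For (b), we may assume that $\ell$ is large. Let $\rho=m/\ell$ and $T=\lfloor\ell/(4v)\rfloor$. We lift the process to $\Z$, so that $h_t(x)-\rho x$ is periodic. By \eqref{eq:poisson} and \eqref{eq:speed}, estimates \eqref{eq:concentration}--\eqref{eq:lower}, and hence \eqref{eq:maxconcentration}, also hold on the ring for this $T$. Consequently,
$$
\EE\max_x\big(h_T(x)-\rho x\big)\leq\EE\max_x\big(h_0(x)-\rho x\big)-TJ(\rho)+C_\eps T^{1/2+\eps}.
$$
The viscosity makes the chain with charge $m$ irreducible, so its stationary law is unique and rotation invariant. We start from this law with $h_0(0)=0$. The quantity $\max_x(h_t(x)-\rho x)-h_t(0)$ is a function of $\eta_t$, so its mean is constant in time. Since $\EE h_T(0)=-Tj_{\ell,m}$, we get $j_{\ell,m}\geq J(\rho)-C_\eps T^{-1/2+\eps}$. Using minima instead of maxima gives the opposite bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:multi}]
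The heat bath is reversible for $\nu_\rho$, so it does not contribute to $\nu_\rho(j)$. The flux is smooth on $[0,K]$, because $\rho$ is a nondegenerate function of $z$ on $[0,\infty)$ and of $1/z$ near $z=\infty$.

For rational $k\in[0,K]$, we run the coupled process $(\eta^N_t,\xi_t)$ with $\xi_0$ distributed as $\nu_k$. At time zero, we couple the charges monotonically at each site, and we choose equal states when the charges are equal. Then $\EE\,\delta(\eta_0^N(x),\xi_0(x))=|\rho^0(x/N)-k|$.

\underline{Step 1: Local limits.} Let $\bar\mu^{N,k}_{t,x}$ be the law of $(\eta^N_{Nt},\xi_{Nt})$ seen from the site $\lfloor Nx\rfloor$. The configuration space is compact. Hence, every subsequence has a further subsequence along which, for all rational $k$, these families converge as Young measures to limits $\bar\mu^k_{t,x}$. The first marginal $\mu_{t,x}$ does not depend on $k$, and the second one is $\nu_k$.

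Let $f$ be a local function and $\tau$ a unit shift. Tested against a function in $C_c^\infty((0,\infty)\times\R^d)$, both $\bar\mu^{N,k}_{t,x}(f\circ\tau-f)$ and $\bar\mu^{N,k}_{t,x}(\bar Lf)=N^{-1}\partial_t\bar\mu^{N,k}_{t,x}(f)$ are $O(1/N)$. So, for a.e.\ $(t,x)$, the measure $\bar\mu=\bar\mu^k_{t,x}$ is translation invariant and $\bar\mu(\bar Lf)=0$ for all local $f$.

\underline{Step 2: The limits are ordered.} We adapt the argument of \cite{Lig76}. Take $f=\delta(\eta(0),\xi(0))$. By translation invariance, $\bar\mu(\bar Lf)$ is $\lambda$ times the mean change of $\delta(a,a')$ in an update of one box. As it vanishes, (C1) and (C2) show that $\eta$ and $\xi$ are comparable in every box, $\bar\mu$-almost surely.

Let $A_{y,z}$ be the event that $n(\eta(y))>n(\xi(y))$ and $n(\eta(z))<n(\xi(z))$. We show by induction on $|y-z|_1$ that it is null. This is known if $y$ and $z$ lie in a common box. Otherwise, let $y'$ be a neighbour of $y$ that is closer to $z$, and take a box containing $y$ and $y'$. It does not contain $z$. By (C3), an update of this box leads from $A_{y,z}$ into $A_{y',z}$ at a rate bounded below by some $\lambda'>0$. As $A_{y',z}$ is null,
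$$
0=\bar\mu\big(\bar L\,\mathbf 1_{A_{y',z}}\big)\geq\lambda'\,\bar\mu(A_{y,z}).
$$
We conclude that, almost surely, $\eta\preceq\xi$ or $\xi\preceq\eta$ on the whole lattice.

Let $\varrho(\eta)$ and $\mathcal J(\eta)$ be the spatial averages of the charge and of $j$. They exist by the ergodic theorem, and for $\xi$ they equal $k$ and $J(k)$. By the ordering, the spatial average of $\delta(\eta(y),\xi(y))$ is $|\varrho-k|$. Since $|j(a)-j(a')|\leq C\delta(a,a')$, we have $|\mathcal J-J(k)|\leq C|\varrho-k|$ for all rational $k$, $\mu_{t,x}$-almost surely. Letting $k\to\varrho$ gives $\mathcal J=J(\varrho)$.

\underline{Step 3: The entropy inequalities.} We introduce the current of discrepancies
$$
\bar\jmath(a,a')=\lambda\,\EE\sum_{y\in\Lambda}y\,\big(\delta(b(y),b'(y))-\delta(a(y),a'(y))\big).
$$
It equals $j(a)-j(a')$ if $a'\preceq a$, and $j(a')-j(a)$ if $a\preceq a'$. Step~2 and the ergodic theorem therefore imply that
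\begin{equation}\label{eq:identify}
\begin{split}
\bar\mu^k_{t,x}\big(\delta(\eta(0),\xi(0))\big)&=\mu_{t,x}(|\varrho-k|),\\
\bar\mu^k_{t,x}(\bar\jmath\,)&=\mu_{t,x}\big(\sgn(\varrho-k)(J(\varrho)-J(k))\big).
\end{split}
\end{equation}
For $\varphi$ as in Definition~\ref{def:entropy}, let
$$
I_N(t)=N^{-d}\sum_y\varphi(t,y/N)\,\EE\,\delta(\eta^N_{Nt}(y),\xi_{Nt}(y)).
$$
To compute the contribution of the box $y+\Lambda$ to $I_N'$, we expand $\varphi$ around $y/N$. The term of order zero is nonpositive by (C1), and the term of order one produces $\bar\jmath$. Thus,
$$
I_N'(t)\leq N^{-d}\sum_y\bar\mu^{N,k}_{t,y/N}\Big(\partial_t\varphi(t,y/N)\,\delta(\eta(0),\xi(0))+\nabla\varphi(t,y/N)\cdot\bar\jmath\,\Big)+\frac CN .
$$
We integrate over a bounded time interval containing the support of $\varphi$, pass to the limit, and insert \eqref{eq:identify}. This shows that the law $Y_{t,x}$ of $\varrho$ under $\mu_{t,x}$ satisfies the hypothesis of Theorem~\ref{thm:diperna} for rational $k$, and by continuity for all $k$. Hence, $\varrho=\rho(t,x)$ holds $\mu_{t,x}$-almost surely for a.e.\ $(t,x)$.

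\underline{Step 4: Convergence of the profile.} Let $n^N_\ell(t,x)$ be the mean charge of $\eta^N_{Nt}$ in the cube of radius $\ell$ around $\lfloor Nx\rfloor$. By Step~3 and the ergodic theorem, $\EE|n^N_\ell-\rho|\to0$ in $L^1_{\rm loc}([0,\infty)\times\R^d)$ when $N\to\infty$ along the subsequence and then $\ell\to\infty$. It follows that, for $\psi\in C_c^\infty(\R^d)$, the functions
$$
t\mapsto\EE\,\Big|N^{-d}\sum_y\psi(y/N)\,n(\eta^N_{Nt}(y))-\int_{\R^d}\psi\rho(t)\diff x\Big|
$$
tend to zero in $L^1_{\rm loc}$. As the initial subsequence was arbitrary, this holds for the full sequence. These functions are uniformly Lipschitz. Indeed, relevant updates occur at rate $O(N^{d+1})$, and each changes the empirical average by $O(N^{-d-1})$ because it conserves the charge. So they tend to zero for every $t$.
\end{proof}

\begin{rem}\label{rem:small}
The following example shows that $\sigma>0$ is not a sufficient hypothesis. Let $d=1$, $E=\{0,1\}$, $R=3$, and let the only nonzero rates be $c(0100,0010)=c(1011,1101)=1$. The rate out of $a=(a_0,a_1,a_2,a_3)$ minus the rate into $a$ equals
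$$
(a_1-a_0)(a_1-a_2)-(a_2-a_1)(a_2-a_3).
$$
This telescopes when summed over boxes, so the Bernoulli measures are invariant, with flux $J(\rho)=\rho(1-\rho)(1-2\rho)$. Take $h_0(x)=\min(x,0)$. Comparison with the planes of slopes $1$ and $1/4$ gives $S_th_0(x)\leq\min(x,\,x/4-3t/32)\leq x/2-t/16$.

On the other hand, let $m_t=\max_x(h_t(x)-x/2)$. The move $1011\to1101$ raises $h$. The move $0100\to0010$ lowers $h$ at one site $x$, but $h(x-2)-(x-2)/2$ has the same value as $h(x)-x/2$ before the move. Hence, only the heat bath can decrease $m_t$. To do so, it must act on one of the three boxes that can change the height at the leftmost maximizer, and the decrease is at most $2$. Thus $\liminf_{t\to\infty}m_t/t\geq-6\sigma$ almost surely. Since $h_t\leq h_0$, every maximizer satisfies $|x|\leq2|m_t|$. For $\sigma<1/96$, the height function therefore does not follow the viscosity solution.
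\end{rem}

\appendix

\section{Proof of the estimates \eqref{eq:poisson}--\eqref{eq:speed}}\label{app:estimates}

We fix an integer $v\geq R(1+4R\lambda)$.

\underline{Estimate \eqref{eq:poisson}.} The height at $x$ is affected by $R$ boxes, and one update changes it by at most $KR$. So $\sup_{s\leq t}|h_s(x)-h_0(x)|$ is at most $KR$ times a Poisson variable of mean $R\lambda t$. This gives the bound on the mean and the first inequality. For $t=1$, a union bound shows that the maximum over $|x|\leq vT$ exceeds $r$ with probability at most $CTe^{-r/(KR)}$. The second inequality follows.

\underline{Estimate \eqref{eq:speed}.} For the boxes contained in $(-vT,vT]$, the two processes use the same clocks, and they make the same update whenever their contents agree. This is also possible on a ring of length at least $4vT$. We maintain an interval $[l_t,r_t]$, initially $[-vT,vT]$, such that the heights agree on $[l_t,r_t]$ and the configurations agree on $(l_t,r_t]$. Agreement on this interval can only be destroyed by a box $x+\Lambda$ for which $\{x,\dots,x+R-1\}$ contains $l_t$ or $r_t$. When such a box rings in either process, we move the endpoint concerned inwards by $R$. Each endpoint moves at rate at most $2R\lambda$. By the exponential Chebyshev inequality, it passes the origin before time $T$ with probability at most $\exp(2(e-1)R\lambda T-vT/R)\leq e^{-T}$.

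\section{Stirring with an explicit threshold}\label{app:stirring}

Here, $E=\{0,1\}$, and we identify $a\in E^\Lambda$ with its set of occupied sites. We justify Remark~\ref{rem:scope}~ii). Stirring is reversible for the Bernoulli measures and irreducible on rings at fixed particle number. So it suffices to prove the analogue of Proposition~\ref{prop:coupling}. In this special case, attractiveness can also be deduced from the criterion in \cite{GS23}.

\begin{lem}
Assume that $c(a,b)=0$ unless $b$ is obtained from $a$ by moving one particle, and let
$$
Gf(a)=\sum_bc(a,b)\big(f(b)-f(a)\big)+\sigma\sum_{\pi}\big(f(\pi a)-f(a)\big),
$$
where $\pi$ runs over the transpositions of $\Lambda$. If $\sigma>\|c\|$, the conclusion of Proposition~\ref{prop:coupling} holds.
\end{lem}

\begin{proof}
Let $G_0$ be the operator $G$ with $\sigma$ replaced by $\|c\|$. Let $\lambda_0=1+(2+|\Lambda|^2)\|c\|$ and $P_0=I+G_0/\lambda_0$, which is a Markov kernel. Take a nondecreasing $f$, a site $y\notin a$, and $a'=a\cup\{y\}$. We define nonnegative numbers
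$$
D_z=f(a')-f(a'\setminus\{z\})\quad\mbox{for }z\in a',\qquad D_z=f(a\cup\{z\})-f(a)\quad\mbox{for }z\notin a .
$$
The two definitions agree for $z=y$. For $z\neq y$, we have $D_z=f(\pi a')-f(\pi a)$ with $\pi=(y\,z)$. A jump of $a'$ out of $z$ lowers $f$ by at most $D_z$, and a jump of $a$ into $z$ raises $f$ by at most $D_z$. Since $f(\pi a')\geq f(\pi a)$ for every $\pi$, we obtain
$$
G_0f(a')-G_0f(a)\geq-\|c\|\Big(2D_y+\sum_{z\neq y}D_z\Big)+\|c\|\Big(\sum_{z\neq y}D_z-|\Lambda|^2D_y\Big)\geq-\lambda_0D_y .
$$
Thus $P_0f(a')\geq P_0f(a)$. By Strassen's theorem, $P_0(a,\cdot)$ and $P_0(a',\cdot)$ have a coupling supported on links. For arbitrary inputs, we glue these couplings along a shortest path and obtain (C1) for $P_0$.

Each transposition $(y\,z)$ has a remaining rate $\sigma-\|c\|>0$. We realize it by the basic coupling: at this rate, each of the jumps $y\to z$ and $z\to y$ is attempted in both copies. This never increases $\delta$. It removes two opposite discrepancies at $y$ and $z$, which gives (C2). It moves a discrepancy to any site without one at a positive rate, which gives (C3). We let $\lambda$ be the total rate of all these updates and $P$ the corresponding mixture.
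\end{proof}

\end{document}
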